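\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{example}[prop]{Example}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} {\it #2}}

\begin{document}

\title[Approximation by Lipschitz quotient mappings]{On the approximation of open and uniform quotient mappings by Lipschitz quotient mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which mappings defined on a manifold of dimension $n\ge3$ can be approximated by Lipschitz quotient mappings. We prove that a continuous mapping between closed oriented Riemannian manifolds of dimensions $n\ge m$ is a uniform limit of Lipschitz quotient mappings if and only if it is quasi-monotone. In particular, every open mapping is such a limit. By a theorem of Walsh, it follows that a mapping is homotopic to a Lipschitz quotient mapping exactly when its image in the fundamental group has finite index.

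Next we show that every uniform quotient mapping from $\R^n$ to $\R^m$ is a uniform limit of Lipschitz quotient mappings, and that every coarse quotient mapping lies at a bounded distance from one.

Finally we characterize the level sets of Lipschitz quotient mappings from $\R^n$ to $\R$, and we answer a question of Randrianantoanina by proving that they are locally connected. An example shows that local connectedness fails for mappings to $\R^2$.
\end{abstract}

\maketitle

\section{Introduction}

A mapping $f:X\to Y$ between metric spaces is \emph{co-Lipschitz} with constant $c>0$ if
$$f(B(x,r))\supset B(f(x),cr)$$
for every open ball $B(x,r)$ in $X$. If $f$ is also Lipschitz, it is a \emph{Lipschitz quotient mapping}. We will use two weaker notions. A \emph{uniform quotient mapping} is a uniformly continuous $f$ such that for each $r>0$ there is $\omega>0$ with $f(B(x,r))\supset B(f(x),\omega)$ for all $x$. A \emph{coarse quotient mapping} is a possibly discontinuous $f$ with a finite modulus of continuity, for which there is $K$ with the following property: for each $R$ there is $r$ such that, for all $x$, every point of $B(f(x),R)$ is within $K$ of a point of $f(B(x,r))$.

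The systematic study of Lipschitz and uniform quotient mappings began with Bates, Johnson, Lindenstrauss, Preiss and Schechtman \cite{BJLPS}; see also \cite{Gr}. The coarse notion is due to Zhang \cite{Z}. When the domain is the plane, Lipschitz quotient mappings are very rigid.

\begin{theorem}\cite{JLPS}
Every Lipschitz quotient mapping from $\R^2$ to $\R^2$ is a homeomorphism followed by a complex polynomial.
\end{theorem}

\begin{theorem}\cite[Proposition~3.5 and Theorem~5.1]{R}
The level sets of a co-Lipschitz uniformly continuous function on $\R^2$ are locally connected. Each of them is a finite union of arcs and rays.
\end{theorem}

In higher dimensions fibers can be unexpectedly large, as Cs\"ornyei \cite{C} showed for mappings from $\R^3$ to $\R^2$. Rigidity was nevertheless expected when the two dimensions agree \cite[Section~1]{BJLPS}. The question whether Lipschitz quotient mappings between Riemannian $n$-manifolds have bounded length distortion, and so are branched coverings, is recorded in \cite{LP}; for $n=2$ they do. Mappings which are merely open behave quite differently.

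\begin{theorem}[Walsh \cite{W75,W76}]\label{walsh}
A continuous mapping $f$ from a compact connected piecewise linear manifold $M$ of dimension at least $3$ to a compact connected ANR $Y$ is homotopic to an open surjection if and only if $f_*\pi_1(M)$ has finite index in $\pi_1(Y)$.
\end{theorem}

Walsh's mappings come with no metric estimates, and they may even raise dimension. We consider two questions, the second of which was asked in \cite{R}.
\begin{itemize}
\item[(Q1)] In dimensions $n\ge3$, are Lipschitz quotient mappings rigid, like branched coverings, or as abundant as open mappings?
\item[(Q2)] Are the level sets of Lipschitz quotient mappings, or of co-Lipschitz uniformly continuous mappings, from $\R^n$ to $\R$ locally connected for $n\ge3$?
\end{itemize}

Our main result answers (Q1). A continuous mapping $f:M\to N$ between closed manifolds is \emph{quasi-monotone} if, for every connected open $V\subset N$, each component of $f^{-1}(V)$ is mapped onto $V$. Open mappings have this property, since the image of such a component is open and closed in $V$. So do surjections with connected fibers. The topological relation between quasi-monotone and open mappings is studied in \cite{W79}.

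\begin{theorem}\label{main}
Let $M$ and $N$ be closed connected oriented Riemannian manifolds with $\dim M\ge3$ and $1\le\dim N\le\dim M$. A continuous mapping $f:M\to N$ is a uniform limit of Lipschitz quotient mappings if and only if it is quasi-monotone.
\end{theorem}

Thus Lipschitz quotient mappings are dense among open mappings. Since close mappings are homotopic, Theorem~\ref{walsh} gives the following.

\begin{cor}\label{homotopy}
For such $M$ and $N$, a continuous mapping $f:M\to N$ is homotopic to a Lipschitz quotient mapping if and only if $f_*\pi_1(M)$ has finite index in $\pi_1(N)$.
\end{cor}

So neither the degree nor the cohomology ring gives any obstruction. For $n\ge3$ there are Lipschitz quotient mappings $S^n\to S^n$ of degree $0$, and these are not even homotopic to branched coverings. Every simply connected closed manifold of dimension at most $n$ is a Lipschitz quotient of $S^n$ and, by way of the torus, of $\R^n$. In contrast, a closed $n$-manifold which is the image of $\R^n$ under a mapping of bounded length distortion has $k$-th Betti number at most $\binom nk$ \cite{P}.

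For Euclidean spaces we obtain:

\begin{theorem}\label{euclid}
Let $n\ge3$, $1\le m\le n$ and $f:\R^n\to\R^m$.
\begin{itemize}
\item[(a)] If $f$ is a uniform quotient mapping, then for each $\e>0$ there is a Lipschitz quotient mapping $F$ with $\sup|F-f|<\e$.
\item[(b)] There is a Lipschitz quotient mapping $F$ with $\sup|F-f|<\infty$ if and only if $f$ is a coarse quotient mapping.
\end{itemize}
\end{theorem}

The answer to (Q2) is positive, and our method also determines which sets occur as level sets.

\begin{theorem}\label{level}
{\rm(a)} The level sets of a continuous co-Lipschitz function on $\R^n$ are locally connected.

{\rm(b)} Let $n\ge3$. A nonempty closed set $E\subset\R^n$ is a level set of a Lipschitz quotient mapping from $\R^n$ to $\R$ if and only if there are $c>0$ and a partition of $\R^n\setminus E$ into open sets $U_+,U_-$ with the following property. For either sign, every point of $U_\pm\cup E$ is the initial point of a $1$-Lipschitz curve $\gamma:[0,\infty)\to\R^n$ with $B(\gamma(t),ct)\subset U_\pm$ for all $t>0$.
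\end{theorem}

Part (a) fails for mappings to $\R^2$ (Example~\ref{example}).

Our method is as follows. A generic piecewise linear mapping between $n$-manifolds fails to be open only along its folds. A fold can be repaired if another sheet of the mapping covers its image. For $n\ge3$ the branch set has positive dimension, and by pushing fingers out of it we can attach small pieces of that sheet densely along the fold (Sections~\ref{sec-model} and~\ref{sec-folds}). To repeat this at smaller scales we must create new sheets, and with them new folds. The main point, in Section~\ref{sec-fill}, is that this recursion can be arranged so that the constants do not deteriorate. The theorems are deduced in Sections~\ref{sec-approx} and~\ref{sec-level}.

Adding sheets and making them meet along fine patterns is an idea from Rickman's construction \cite{Ri} and its extension by Drasin and Pankka \cite{DP}. Self-similar iteration of a branched covering is used by Heinonen and Rickman \cite{HR}. The mappings in those papers have no folds. We do not treat non-orientable manifolds, and we do not know whether $N$ in Theorem~\ref{main} can be any polyhedron of dimension at most $\dim M$.

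From now on $n\ge3$, $I=[-1,1]$, and $|\cdot|$ is the maximum norm. Similarities are taken with respect to this norm. PL stands for piecewise linear, and $C$ denotes constants which may change from line to line.

\section{Good points and configurations of finite type}

In this section we reduce the co-Lipschitz condition to a pointwise one, and we explain how constants are kept uniform on non-compact domains.

\begin{defn}
A mapping $f$ is \emph{$c$-good} at $x$ if there are arbitrarily small $r>0$ with $f(B(x,r))\supset B(f(x),cr)$.
\end{defn}

The next argument is standard in the theory of metric regularity, cf.\ \cite{I}.

\begin{lemma}\label{good}
Let $X$ be a metric space whose closed balls are compact, and let $Y$ be a geodesic space. If a continuous $f:X\to Y$ is $c$-good at every point, then it is co-Lipschitz with constant $c/3$.
\end{lemma}

\begin{proof}
Given $x_0$ and $y$, let $x$ minimize $d(f(x),y)+\frac c3d(x,x_0)$. Suppose that $f(x)\ne y$. For a suitable small $r$, some point of $B(x,r)$ has its image closer to $y$ by $cr/2$, which contradicts minimality. Hence $f(x)=y$ and $\frac c3d(x,x_0)\le d(f(x_0),y)$.
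\end{proof}

A PL mapping $f$ between oriented $n$-manifolds is \emph{positive} at an interior point $x$ if all its affine pieces at $x$ have positive determinant. Suppose that their inverses have norms at most $1/c$. Close to $x$ the mapping is affine on rays from $x$, so $|f(x')-f(x)|\ge c|x'-x|$, and its local degree is positive. Therefore $f$ is $c$-good at $x$. The same holds if all the determinants are negative. It also follows that segments can be lifted, with length multiplied by at most $1/c$, as long as the lift stays in a compact set where $f$ is positive with this constant.

A point is \emph{regular} if $f$ is a positive local homeomorphism there. The positive points which are not regular lie in a polyhedron of codimension $2$.

We use general position, regular neighborhoods and the following facts from \cite[Chapters~1 and~3]{RS}.
\begin{itemize}
\item[(P1)] Let $A\subset X$ be PL $n$-balls. If $A\subset\Int X$, then $\overline{X\setminus A}\cong\partial A\times I$. If $A\cap\partial X$ is an $(n-1)$-ball, then $\overline{X\setminus A}$ is a ball. A PL homeomorphism between the boundaries of two balls extends to the balls.
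\item[(P2)] Two PL embeddings of a finite disjoint union of $d$-balls into a connected oriented $d$-manifold without boundary, $d\ge2$, which induce the same orientations, differ by a compactly supported PL homeomorphism.
\end{itemize}

We work in one of two settings, with $1\le m\le n$.
\begin{itemize}
\item[(I)] $M$ and $N$ are as in Theorem~\ref{main}, of dimensions $n$ and $m$, and are smoothly triangulated.
\item[(II)] $M$ is an open subset of $\R^n$ and $N=\R^m$.
\end{itemize}
In setting (II) we tile $M$ by unit cubes if $M=\R^n$, and by its Whitney cubes otherwise. The side of a tile $Q$ is $l(Q)$; the sides of touching tiles differ by a factor of at most $4$. Let $Q^k$ be the union of the tiles reached from $Q$ in at most $k$ steps between touching tiles. A set is \emph{near} $Q$, or near a point of $Q$, if it lies in $Q^k$, where $k$ may depend on the stage of the construction but not on $Q$. Such a set is within $Cl(Q)$ of $Q$.

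\begin{defn}
A \emph{configuration} is a PL mapping $f:M\to\R^d$ together with a finite list of objects assigned to each tile $Q$. The objects are labels, polyhedra in $M$ or $\R^d$, and PL mappings of fixed polyhedra into $M$ or $\R^d$. Those in $M$ must lie near $Q$. The configuration has \emph{finite type} if, for each $k$, its restrictions to the sets $Q^k$ fall into finitely many classes under the substitutions $x\mapsto ax+b$ in $M$ and $y\mapsto ay+b'$ in $\R^d$, with the same $a>0$.
\end{defn}

Finite type is used in two ways. First, bi-Lipschitz bounds, and parameters which have to be small or large near each tile, can be taken uniform after scaling by $l(Q)$.

Second, finite type is preserved by local choices. Suppose that near each tile we must add objects or alter $f$, that the requirements involve only the configuration near that tile, and that a choice is possible whatever was chosen before. Color the tiles with finitely many colors so that tiles of one color have disjoint sets $Q^k$, with $k$ large. Then treat one color at a time, making equivalent choices for equivalent tiles. The result again has finite type.

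Our constructions are all of this kind, and we apply these two remarks without further comment. In setting (I) we read $Q=Q^k=M$ and $l(Q)=1$, and finite type just means finite.

A Lipschitz mapping $f:M\to\R^d$ in setting (II) has approximations of finite type. Divide each tile into $2^{kn}$ equal cubes and triangulate by coning cells from their centers. Assign each vertex to a tile $Q$ containing it, round the value of $f$ there to a point of $2^{-k}l(Q)\Z^d$, and interpolate. We call the result a \emph{rounding} of $f$. It differs from $f$ on $Q$ by at most $C2^{-k}l(Q)$. If $|f|\le Cl(Q)$ on each $Q$, the origin of $\R^d$ may be included among the objects.

\section{The model mapping}\label{sec-model}

We now describe two ways of modifying a PL mapping. To \emph{cross-glue} two sets along a flat $(n-1)$-cell lying in both, we cut each of them along the cell and attach each lip of one cut to the opposite lip of the other.

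Write $y=(y',y_n)\in\R^n$ and $y''=(y_2,\dots,y_{n-1})$, and call $y_n$ the height. Set
\begin{gather*}
P=\{0\le y_n\le3,\ |y'|\le8-2y_n\},\qquad P_t=P\cap\{y_n\le t\},\qquad D=P_0,\\
W=[-9,9]^{n-1}\times[-15,3],\qquad T_0=I^{n-1}\times[1,3],\qquad o=(0,3).
\end{gather*}
Thus $P$ is a frustum with base $D$, $W$ is a cube, and $T_0\subset P\subset W$. Let $\Gamma$ be the union of the bottom and side faces of $T_0$.

Cross-glue $T_0$ and $W$ along
$$H=\{y\in T_0:\ y_1=0,\ y_n\ge2+3|y''|\}.$$
The resulting space $\widehat T_0$ is a cone, whose vertex $\hat a$ lies over $a=(0,2)$. The base of the cone is obtained by slitting two spheres and gluing the two resulting discs, so it is a sphere. Hence $\widehat T_0$ is a PL ball with $\Gamma$ in its boundary, and by (P1) we can identify it with $T_0$ by a PL homeomorphism fixing $\Gamma$. The projection $\widehat T_0\to W$, extended by the identity on $P\setminus T_0$, is our \emph{model mapping}
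$$g:P\to W.$$
It is positive on $\Int P$, and $g(T_0)=W$. By degree theory,
\begin{equation}\label{onto}
G(P)\supset W\quad\text{for every continuous $G:P\to\R^n$ with $G=g$ on $\partial P$.}
\end{equation}

In the rest of this section $f:M\to N'$ is a PL mapping between oriented $n$-manifolds.

\begin{defn}
A positive point is a \emph{winding point} if, in suitable PL charts, $f$ is there the two-fold covering of $\R^n$ branched along a subspace of codimension $2$. A \emph{link} between two points is a pair of PL paths $\gamma_1,\gamma_2:[0,1]\to M$ leading to them from a common winding point, such that $f\gamma_1=f\gamma_2$, and $\gamma_1(t),\gamma_2(t)$ are distinct regular points for $t>0$.
\end{defn}

\begin{lemma}\label{plant}
For $\al$ in a finite set, let $s_\al:W\to N'$, $e_\al:P\to M$ and $v_\al:W\to M$ be PL embeddings such that:
\begin{itemize}
\item[(i)] $fe_\al=s_\al|_P$, $fv_\al=s_\al$, and all points of $e_\al(T_0)\cup v_\al(W)$ are regular;
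\item[(ii)] the sets $e_\al(P)$ and $v_\al(W)$, called \emph{obstacles}, are pairwise disjoint, except that the bases $e_\al(D)$ may meet each other;
\item[(iii)] $e_\al(o)$ and $v_\al(o)$ are joined by a link which meets the obstacles only at these two points.
\end{itemize}
Then there are disjoint balls $X_\al$ and a PL mapping $f'$, equal to $f$ outside them, such that $f'$ is positive on $X_\al$, $f'(X_\al)=f(X_\al)$, and
$$f'e_\al=s_\al g.$$
The ball $X_\al$ can be taken in any given neighborhood of the union of $e_\al(T_0)$, $v_\al(W)$ and the link. The same holds for families of finite type.
\end{lemma}

\begin{proof}
Since $n\ge3$, winding points are not isolated, and paths in general position are embedded and disjoint. We perturb the image paths and lift them. In this way we may assume that each link is an embedded arc and that different links are disjoint. So it is enough to treat one index, which we omit.

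Consider the involution which exchanges $\gamma_1(t)$ with $\gamma_2(t)$, and $e(y)$ with $v(y)$ for $y\in T_0$. It extends to a PL involution of a neighborhood of these sets which preserves $f$. The quotient of this neighborhood is a PL manifold, and $f$ induces on it a local homeomorphism. The quotient contains a copy of $T_0$ and an arc joining $o$ to the branch locus.

Take a small box around the far end of the arc, parametrized as $I^{n-1}\times[4,6]$ so that the branch locus in it is $\{y_1=0,\ y_n=5\}$. Reroute the arc so that it first meets the box in the bottom face. Prolong $T_0$ slightly upwards, and thicken the arc to a handle which joins the top face of $T_0$ to the bottom face of the box. The handle can be chosen to miss the branch locus and the rest of the obstacles. If the orientations require it, replace $y_1$ by $-y_1$ in the box. By (P1) and (P2), the two parametrizations extend over the handle.

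We have embedded $T=I^{n-1}\times[1,6]$ in the quotient. Its preimage is a ball $\widetilde T\subset M$ on which $f=\Theta w$. Here $w:\widetilde T\to T$ is the two-fold covering branched along $\{y_1=0,\ y_n=5\}$, and $\Theta:T\to N'$ is locally injective and equals $s$ on $T_0$.

Let $h:T\to T$ be the conical homeomorphism which fixes $\partial T$ and takes $(0,5)$ to $a$. It moves the branch locus to $\{y_1=0,\ y_n=2+3|y''|\}$. Let $f''=\Theta hw$ on $\widetilde T$ and $f''=f$ elsewhere. Then $f''$ is positive on $\widetilde T$, and $f''(\widetilde T)=f(\widetilde T)$. The set $(hw)^{-1}(T_0)$ consists of two copies of $T_0$ cross-glued along $H$, one containing $e(\Gamma)$ and the other $v(\Gamma)$. Together with $v(W\setminus T_0)$ it forms a copy of $\widehat T_0$. Thus we have a PL embedding
$$e':T_0\to X_0=\widetilde T\cup v(W),\qquad e'|_\Gamma=e|_\Gamma,\qquad f''e'=sg.$$

The set $X_0$ is a ball, being the union of the balls $\widetilde T$ and $v(\overline{W\setminus T_0})$ along the disc $v(\Gamma)$. Enlarge it to a ball $X$ by adding a thin collar along $\partial X_0\setminus e(\Gamma)$, which tapers off at the rim of $e(\Gamma)$ and misses $e(P\setminus T_0)$. Both $e(T_0)$ and $e'(T_0)$ meet $\partial X$ exactly in $e(\Gamma)$. By (P1), $e'e^{-1}$ extends to a PL homeomorphism $k$ of $X$ which fixes $\partial X$. We put $f'=f''k$ on $X$.
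\end{proof}

The second modification creates sheets. Let $x$ be a regular point and let $B=\chi(I^n)$ be a PL ball with $f(x)\in\Int B$. Take a small ball $X$ around $x$ which $f$ maps homeomorphically onto a cube in the chart $\chi$. Inside this cube take a flat $(n-1)$-cube through $f(x)$, the \emph{slit}. Cross-glue $X$ along the slit with one half of the double of $B$.

The double is a sphere, and it becomes a ball when cut along the slit. So the result is a ball with boundary $\partial X$, which we identify with $X$, keeping the boundary fixed. The natural projection gives a new mapping on $X$, and we say that we have \emph{inserted a bubble over $B$ at $x$}. The interior of the slit half of the double is the \emph{sheet} of the bubble. The other half is mapped homeomorphically onto $B$, with the orientation reversed, and on the rest of $X$ the mapping is positive. A path which crosses the slit passes between the old sheet and the new one, and the rim of the slit contains winding points.

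\section{Covering the folds by copies of the model}\label{sec-folds}

Here we introduce the hypothesis common to all our applications. We then show that it yields a PL mapping whose folds are covered by the bases of copies of $g$.

\begin{defn}
A \emph{system} for a continuous $f:M\to N$ is a family of points $x_j\in M$ and PL balls $B_j=\chi_j(I^m)\subset N$, with $f(x_j)\in\Int B_j$, such that:
\begin{itemize}
\item[(S1)] every $x\in M$ is joined to some $x_i$ by a path in $f^{-1}(\Int B_i)$;
\item[(S2)] for every $j$ and $y\in\partial B_j$ there is $i$ such that $y\in\Int B_i$, a path in $f^{-1}(\Int B_j)$ joins $x_j$ to $x_i$, and $y$ lies in the closure of the component of $\Int B_i\cap\Int B_j$ containing $f(x_i)$.
\end{itemize}
In setting (I) the family must be finite. In setting (II) the mapping $f$ with the objects $x_j,\chi_j$ must have finite type, and the paths must stay near their initial points.
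\end{defn}

We write $y\in\St(x)$ if $f(x)$ and $y$ are connected by a chain of at most five successively intersecting balls $B_j$ whose points $x_j$ are near $x$. Let $N'=N\times\R^{n-m}$, and let $\pi:N'\to N$ be the projection.

A \emph{cap} of a PL mapping $f_1:M\to N'$ is a PL ball $A\subset M$, together with a PL embedding $\chi_A:I^n\to N'$ and a number $t_A\in(0,1)$, with two properties. First, $f_1$ maps $A$ onto $\chi_A(t_AI^n)$ by an orientation reversing homeomorphism. Second, it maps an outer collar of $A$ homeomorphically onto an inner collar of $f_1(A)$.

For each face $\Delta$ of $t_AI^n$ fix a similarity $\tau_\Delta$ taking $D$ onto $\Delta$ and $P$ into $t_AI^n$. For an integer $p$, let $\lambda_k$, $1\le k\le p^{n-1}$, be the homotheties of ratio $1/p$ whose images of $D$ tile $D$. For large $p$ and each triple $\al=(A,\Delta,k)$ we define
\begin{equation}\label{triples}
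s_\al=\chi_A\tau_\Delta\lambda_k:W\to N',\qquad e_\al=\text{the lift of $s_\al|_P$ to the collar of $A$}.
\end{equation}
The sides of $P$ have slope $1/2$, so the frusta $e_\al(P)$ meet only along their bases. The bases cover $\partial A$.

\begin{prop}\label{prepare}
Suppose that $f$ has a system. Then there is a PL mapping $f_1:M\to N'$ which is positive outside a locally finite family of disjoint caps, and which has the following property. For every large $p$ there are a set $\mathcal A$ of triples, a PL mapping $f_2$ and $c>0$ such that:
\begin{itemize}
\item[(a)] $f_2=f_1$ on the caps, $f_2$ is positive outside them, and $f_2e_\al=s_\al g$ for $\al\in\mathcal A$;
\item[(b)] $\pi f_2|_A$ is $c$-good at each point of $\partial A\setminus\bigcup_{\al\in\mathcal A}e_\al(D)$, and $\mathcal A$ contains all triples if $m=n$;
\item[(c)] each $B_j$ is covered by the sets $\pi f_2(A)$ with $A$ near $x_j$;
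\item[(d)] $\pi f_2(x)\in\St(x)$ for all $x$, and $\pi s_\al(W)\subset\St(x)$ for $x\in e_\al(P)$, $\al\in\mathcal A$.
\end{itemize}
All these data have finite type. If $N=\R^n$ and the $\chi_j$ are homotheties, then so are the $\chi_A$.
\end{prop}

For the proof we need a consequence of classical dimension theory.

\begin{lemma}\label{avoid}
Let $K_1,K_2\subset I^n$ be compact polyhedra which miss the faces $y_3=\pm1$. Suppose that no component of $K_r$ meets both faces $y_r=\pm1$, for $r=1,2$. Then a path in $I^n\setminus(K_1\cup K_2)$ joins the faces $y_3=\pm1$.
\end{lemma}

\begin{proof}
For $r=1,2$ there is a closed set $L_r$ which separates the faces $y_r=\pm1$ and misses $K_r$. If there were no path, then $L_3=K_1\cup K_2$ would separate the faces $y_3=\pm1$. But $L_1\cap L_2\cap L_3=\emptyset$, whereas closed sets separating different pairs of opposite faces of a cube have a common point \cite[Section~IV.1]{HW}.
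\end{proof}

\begin{proof}[Proof of Proposition~\ref{prepare}]
We regard $f$ as a mapping into $N\times\{0\}$. Let $l_j$ be the side of the tile of $x_j$, and put
$$B_j'=\{(\chi_j(u),l_jz):\ |u|+|z|\le1\}\subset N'.$$
Using a fixed positively homogeneous PL homeomorphism of $\R^n$, write $B'_j=\chi_j'(I^n)$; for $m=n$ take $\chi'_j=\chi_j$. Set $B_j^t=\chi'_j(tI^n)$ and $B_j^\circ=\Int B_j^{t_0}$.

If $t_0<1$ is close enough to $1$, then (S2) and compactness give the following. The set $(B_j\times\{0\})\setminus B_j^\circ$ is covered by the relative interiors of finitely many sets $O\subset B'_j$ which are convex polytopes in the chart $\chi'_j$. We call them the \emph{patches} of $j$. Each patch has an index $i\ne j$, its \emph{server}, such that
\begin{equation}\label{patch}
\begin{gathered}
O\subset B_i^\circ,\qquad\text{a path in $f^{-1}(B_j^\circ)$ joins $x_j$ to $x_i$},\\
\text{a path in $B_i^\circ\cap B_j^\circ$ joins $f(x_i)$ to $O$.}
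\end{gathered}
\end{equation}
Likewise, by (S1), each tile is covered by finitely many connected open sets near it, each of which contains some $x_i$ and has its closure in $f^{-1}(B_i^\circ)$. These properties survive small changes of $f$, of the points and of the paths.

\step{1}{Confining the negative part to small caps.}

Perturb $f$ to a PL mapping which embeds each simplex of a fine triangulation. Let $\sigma$ be an $n$-simplex whose orientation is reversed. Choose a small chart $\chi:I^n\to N'$, a homothety in setting (II), with $f(\sigma)\subset\Int\chi(\frac12I^n)$, and choose a ball $A\subset\Int\sigma$. By (P1), $f|_{\partial\sigma}$ extends to a homeomorphism of $\sigma\setminus\Int A$ onto $\chi(\frac12I^n)\setminus\Int f(\sigma)$. This extension preserves orientation, since its image lies on the other side of $f(\partial\sigma)$. Extend it further by a homeomorphism of $A$ onto $\chi(\frac12I^n)$.

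We call $A$ a \emph{small cap}. We give it the single patch $O=\chi(I^n)$, and a server $i$ coming from one of the above open sets which contains $\sigma$. Then $O\subset B_i^\circ$, and a path in $f^{-1}(B_i^\circ)$ joins $x_i$ to the collar of $A$.

The new mapping, still called $f$, is positive outside the small caps. We move the points $x_j$ and our paths in $M$ off the small caps, within the simplices containing these, and then into general position. Now they consist of regular points.

\step{2}{Inserting bubbles.}

For a fixed cap and any $p$, each cube $\tau_\Delta\lambda_k(W)$ meets a bounded number of the others. So there is $q=q(n)$ such that the triples of each cap can be colored with $q$ colors, the cubes of one color being disjoint.

A \emph{client} of $i$ is an index, or a small cap, which has a patch with server $i$. For each $i$, each client $j$ of $i$ and each color $\nu$, we insert a bubble over $B_i^t$ at a point very close to $x_i$. We denote its sheet by $V(i,j,\nu)$. If $i$ has no clients, we insert one bubble anyway. The bubbles of a given $i$ get different values $t\in(t_0,1)$. The negative half of such a bubble is a cap with chart $\chi_i'$, and we give it the patches of $i$. For a cap $A$, let $j(A)$ be the index of its bubble, or $A$ itself if $A$ is small.

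The choices are made in the following order. First choose the numbers $t$. Next choose the insertion points so that, among those near any one tile, the images are distinct and miss the images of the boundaries of the caps. Then adjust the paths to run between insertion points, with images in general position. Finally make the slits so small that they meet the images of these paths only at the ends. The resulting mapping is $f_1$.

Let $A$ be a cap, $O$ one of its patches, $i$ the server of $O$, and $V$ the sheet of a bubble of $i$. Let $y\in O\cap\Int f_1(A)$ be close to $\partial f_1(A)$. We claim that
\begin{equation}\label{linked}
\text{the points over $y$ in $V$ and in the collar of $A$ are joined by a link.}
\end{equation}
If $A$ is small, we start at a winding point of the bubble of $V$. One path runs in the old sheet to the collar of $A$, and then within the collar. Its image lies in $B_i^\circ$, so the other path can follow it in $V$.

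If $A$ belongs to a bubble of $j$, we start at a winding point of that bubble. One path stays in the sheet of that bubble throughout. The other runs in the old sheet along the first path of \eqref{patch}, and passes through the slit into $V$. Then both follow the second path of \eqref{patch}, and continue to $y$ in the convex set $O\cap\Int f_1(A)$, going around the slits.

This proves \eqref{linked}. The links stay near $A$, and their images lie in $\Int B'_i$ or in $\Int B_i'\cup\Int B'_j$, respectively.

\step{3}{Applying Lemma~\ref{plant}.}

Let $\mathcal A$ consist of all triples of small caps, and of those other triples for which $s_\al(D)$ meets $N\times\{0\}$. Call $t_A-|u|$ the \emph{depth} of $\chi_A(u)$. Fix a small $\eta>0$, and then let $p$ be large. For $\al=(A,\Delta,k)\in\mathcal A$, let $J_\al$ be the radial segment, in the chart $\chi_A$, from $s_\al(o)$ to depth $\eta$. Some patch $O$ of $A$ contains $s_\al(W)\cup J_\al$. Let $i$ be its server and $\nu$ the color of $\al$, and let $v_\al$ be the lift of $s_\al$ to $V(i,j(A),\nu)$.

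Let $\Sigma$ be the union of the lifts of the sets $O\cap\partial f_1(A)$ to the sheets $V(i,j(A),\nu)$, over all $A$, $O$ and $\nu$. This closed set misses the caps and the slits, and does not depend on $p$. As $p\to\infty$, the sets $v_\al(W)$ shrink and approach $\Sigma$, while the sets $e_\al(P)$ approach the caps. Two sets $v_\al(W)$ in the same sheet come either from caps whose boundaries have disjoint images, or from triples of one cap and one color. Hence conditions (i) and (ii) of Lemma~\ref{plant} hold for large $p$.

We turn to (iii). No cube $s_\beta(W)$ of the cap $A$ reaches a greater depth than $s_\al(o)$, and the depth increases along $J_\al$. Therefore, since $\eta$ is small and $p$ is large, the lifts of $J_\al$ from $e_\al(o)$ and $v_\al(o)$ meet the obstacles only at their initial points. It remains to link their end points.

Let $Y$ be the $n$-manifold of pairs of distinct regular points with the same image. For a given cap, the pairs of end points lie in a compact set $Y_0\subset Y$ independent of $p$, namely the set of pairs as in \eqref{linked} with $V=V(i,j(A),\nu)$ and $y$ of depth $\eta$. Both points of such a pair lie outside $\Sigma$.

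Take a pair in $Y_0$ and a link for it. With a short initial part removed, the link is a path in $Y$, which we may assume embedded. The removed part misses the obstacles for large $p$, and so do small connected neighborhoods of the two ends of the path. Thicken the path to a thin PL cube $I^n\subset Y$ whose faces $y_3=\pm1$ lie in these neighborhoods. Let $K_r$ be the set of pairs in this cube whose $r$-th point lies in an obstacle. For large $p$ only the disjoint small sets $v_\beta(W)$ contribute. As the projections $Y\to M$ are local homeomorphisms, the components of $K_r$ are small. By Lemma~\ref{avoid}, all pairs in a neighborhood of the given one have links which miss the obstacles. Finitely many such neighborhoods cover $Y_0$, so (iii) holds for large $p$.

Lemma~\ref{plant} now gives $f_2$ satisfying (a). A point of $\partial A$ outside the chosen bases has image $(\chi_j(u),l_jz)$ with $|u|+|z|=t_A$ and $z\ne0$. Within $f_2(A)$ we can move $u$ a little in any direction if we shorten $z$ by the same amount, and this proves (b). Property (c) holds because $B_j\times\{0\}$ is covered by $B_j^\circ$ and the sets $B_i^\circ$ of its servers.

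Finally, the old and new values at a point lie in one ball $B'_i$ in Step~1, in one ball in Step~2, and in the union of two intersecting balls in Step~3. Also $s_\al(W)$ lies in a single ball and contains $f_2(e_\al(P))$. This proves (d).
\end{proof}

\section{Making the model co-Lipschitz along its base}\label{sec-fill}

The mapping $g$ is not open at the points of $D$. In this section we correct this without changing its boundary values.

\begin{theorem}\label{fill}
There are a Lipschitz mapping $G:P\to W$ and $c>0$ such that $G=g$ on $\partial P$ and on a neighborhood of $\partial P\setminus D$ in $P$, and $G$ is $c$-good, as a mapping into $\R^n$, at every point of $\Int P\cup D$.
\end{theorem}

\begin{proof}
We first construct a mapping $g_1$ with the boundary values of $g$, whose base and folds are covered by the bases of smaller copies of $g$. Then we iterate.

\step{1}{Sheets over the base.}

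Let $W'\subset W''\subset W$ be concentric cubes, each in the interior of the next, with $P_2\subset\Int W'$. Let $q$ be the number of colors used above. Insert $q$ bubbles over $W'$, with tiny vertical slits, at distinct points with $y_n=3/2$ and $|y'|=2$. Call the new mapping $g_0$, the sheets $V_\nu$, and the negative halves $A_\nu$. Let $\Lambda_\nu$ be the link whose image descends vertically from the lower rim of the $\nu$-th slit to height $1$. Let $X$ be the union of $P_1$, of its lifts to the sheets $V_\nu$, and of the links $\Lambda_\nu$.

Let $\widetilde W\subset\Int T_0$ be the compact part of the $W$-sheet of $\widehat T_0$ lying over $W''$. Join $A_\nu$ to $\hat a$ by a path $\beta_\nu$ which runs in $V_\nu$ to the slit, passes through it, and continues in the old sheet. We keep its image in $W'$ and above height $1$, and by general position we make it miss the links. Then $\widetilde W\cup\bigcup(A_\nu\cup\beta_\nu)$ is a compact subset of $\Int P\setminus X$. Let $U$ be an open neighborhood of it with $\overline U\subset\Int P\setminus X$. Since $\Int P\setminus P_1$ is convex, there is a convex polytope $R$ with
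$$\overline U\subset R\subset\Int P\setminus P_1.$$

\step{2}{A system on $U$.}

We use setting (II) with $M=U$ and $m=n$. Let $K\subset U$ be a compact path connected neighborhood of $\bigcup(A_\nu\cup\beta_\nu)$ with $g_0(K)\subset\Int W''$. Let $f$ be a rounding of $g_0|_U$. For a vertex $x$ assigned to $Q$, let $B_x$ be the closed cube with center $f(x)$ and radius $\theta l(Q)$. We take $\theta$ small, and then the rounding fine. We claim that the pairs $(x,B_x)$ for all vertices, together with the pairs $(x,W'')$ for vertices in $K$, form a system whose balls lie in $W$.

Condition (S1) is clear. The balls are convex, so the requirement on components in (S2) is automatic. There are three cases.

If $x\in K$, then $B_x\subset\Int W''$, and (S2) for $(x,B_x)$ holds with the pair $(x,W'')$.

Let $x\notin K$. Every segment of length at most $2\theta l(Q)$ from $g_0(x)$ has a lift from $x$ inside $\Int Q^1$, since $g_0$ is positive outside the $A_\nu$. In particular $B_x\subset W$. Given $y\in\partial B_x$, lift the segment to $f(x)+\frac9{10}(y-f(x))$ and pass to a nearest vertex $z$. The radius of $B_z$ is at least $\theta l(Q)/4$, so (S2) holds with $(z,B_z)$.

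Finally consider a pair $(x,W'')$ and $y\in\partial W''$. Let $l_0$ be the least side of a tile meeting a fixed compact neighborhood of $\widetilde W$ in $U$. Go from $x$ to $\hat a$ within $K$. Then follow a lift of the segment $[a,y]$ in $\widetilde W$, stop when the image is at distance $\theta l_0/10$ from $y$, and pass to a nearest vertex $z$. Again (S2) holds with $(z,B_z)$.

\step{3}{Normalizing the folds.}

Let $f_1$ be given by Proposition~\ref{prepare}; recall that it does not depend on $p$. From now on a face $\Delta$ is understood to carry the label of its cap $A$. The mapping $s_\Delta=\chi_A\tau_\Delta$ is a similarity, of ratio $r_\Delta$ say. Let $\bar s_\Delta$ be $s_\Delta$ followed by the reflection in the hyperplane of $s_\Delta(D)$. The polyhedra
$$S_A(t)=f_1(A)\cup\bigcup_\Delta\bar s_\Delta(P_t),\qquad0<t\le1,$$
are PL balls. For small $t$ we embed $S_A(t)$ in $U$ by unfolding: on the cube we use the inverse of $f_1|_A$, and on each frustum we reflect and then lift to the collar of $A$.

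The embedded balls have disjoint connected neighborhoods $U_A\subset U$. By (P2), a PL homeomorphism supported in $U_A$ turns the embedding into a similarity $\phi_A$ of small ratio $\kappa$, with $\phi_A(S_A(1))\subset U_A$. By finite type, one $\kappa$ serves for all caps. \emph{It is fixed before $p$ is chosen.}

Now let $p$ be large, take $f_2$ from Proposition~\ref{prepare}, and change variables in $U$ by these homeomorphisms. Then \eqref{triples} becomes
$$e_\al=u_\Delta\lambda_k,\qquad s_\al=s_\Delta\lambda_k,$$
where $u_\Delta=\phi_A\bar s_\Delta$ is a similarity of ratio $\kappa r_\Delta$. The sets $u_\Delta(P_1)$ lie in $R$ and have disjoint interiors.

Replace $g_0$ by $f_2$ on $U$. The mapping $f_2$ is locally Lipschitz with a uniform constant, and by (d) we have $|f_2-g_0|\le Cl(Q)$ on each tile $Q$. So the result is continuous across $\partial U$, and hence Lipschitz on $P$.

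\step{4}{Copies of the model along the base.}

Color the cubes $\lambda_k(W)$ with $q$ colors, those of one color being disjoint, and lift a cube of color $\nu$ to $V_\nu$. Prolong $\Lambda_\nu$ over the straight segment in $P_1$ leading to $\lambda_k(o)$. The obstacles lie over heights at most $3/p$, so Lemma~\ref{plant} applies with $s=e=\lambda_k$. For large $p$ all the changes take place in a compact subset of $\Int P\setminus\overline U$.

We treat $D$ as one more face, with $s_D=u_D=\mathrm{id}$ and $r_D=1$, and we write $\al=(\Delta,k)$ for all faces.

\step{5}{Resetting the scale.}

The $p^{n-1}$ disjoint balls $\lambda_k(R)$ lie in the connected open set $\Int P_1\setminus\bigcup_k\lambda_k(P_1)$. This set contains a cube independent of $p$. So it has room for at least $(\kappa p)^n/C$ disjoint homothetic copies of $R$ of ratio $1/(\kappa p)$, which exceeds $p^{n-1}$ for large $p$. We now fix $p$. By (P2) there is a PL homeomorphism $h$, compactly supported in this open set, such that $E_k=h\lambda_k:P\to P_1$ satisfies
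\begin{equation}\label{reset}
E_k=\lambda_k\text{ on }P_1,\qquad E_k|_R\text{ is a homothety of ratio }1/(\kappa p).
\end{equation}
Change variables by $u_\Delta hu_\Delta^{-1}$ on each $u_\Delta(P_1)$, including $\Delta=D$. We obtain a Lipschitz mapping $g_1:P\to W$, equal to $g$ on a neighborhood of $\partial P$, with
$$g_1e_\al=s_\al g,\qquad\text{where now }e_\al=u_\Delta E_k.$$
Here $s_\al$ is a similarity of ratio $r_\al=r_\Delta/p\le\frac12$, and $s_\al(W)\subset W$.

We call the sets $e_\al(P)$ \emph{cells}. They meet only along their bases, and they form a locally finite family away from $\partial U$. Their bases cover $D$ and the boundaries of all caps. At a point of $\Int P\setminus\partial U$ lying in no base, $g_1$ is PL with determinants of one sign. By finite type it is $c_1$-good there, with a uniform $c_1>0$.

\step{6}{Iteration.}

For a word $w=\al_1\dots\al_d$ let $e_w$ and $s_w$ be the corresponding compositions, and let $r_w=r_{\al_1}\cdots r_{\al_d}$. By \eqref{reset}, $E_ku_\Delta$ maps $P_1$ into itself by a similarity of ratio $r_\Delta/p$, both for $\Delta=D$ and for $\Delta\ne D$. Since
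$$e_w=u_{\Delta_1}(E_{k_1}u_{\Delta_2})\cdots(E_{k_{d-1}}u_{\Delta_d})E_{k_d},$$
and there are only finitely many $E_k$, we get
\begin{equation}\label{bilip}
C^{-1}r_w|x-x'|\le|e_w(x)-e_w(x')|\le Cr_w|x-x'|
\end{equation}
with $C$ independent of $w$.

Define $g_{d+1}$ from $g_d$ by replacing $s_wge_w^{-1}$ with $s_wg_1e_w^{-1}$ on each $e_w(P)$ with $w$ of length $d$. These sets have disjoint interiors, the boundary values do not change, and by \eqref{bilip} the new pieces are $L$-Lipschitz with one constant $L$. By induction every $g_d$ is $L$-Lipschitz: cut a segment at the points where it leaves the sets containing its end points. Since $|g_{d+1}-g_d|\le C2^{-d}$, the mappings converge to an $L$-Lipschitz $G:P\to W$. It equals $g_1$ outside the interiors of the cells, and
\begin{equation}\label{self}
Ge_w=s_wG.
\end{equation}
In particular $G=g$ on $\partial P$, and $G(P)=W$ by \eqref{onto}.

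Let $z\in\partial P\setminus D$. If $z$ lies in no cell, then $G=g$ in a neighborhood of $z$. Otherwise $z=\lambda_k(z^*)$, where $z^*\in\partial P\setminus D$ has $p$ times the height of $z$. If $G=g$ around $z^*$, then $G=g_1=g$ around $z$, by \eqref{self}. Heights are at most $3$, so induction shows that $G=g$ on a neighborhood of $\partial P\setminus D$.

\step{7}{Every point $x\in\Int P\cup D$ is good.}

The mapping $g_1$ is open on a neighborhood of $e_\al(T_0)$ which meets no other cell, and $g_1e_\al(T_0)=s_\al(W)=Ge_\al(P)$. Let $N_\al$ be the union of $e_\al(P)$ and such a neighborhood. By finite type, we may assume that $N_\al$ has diameter at most $Cr_\al$, and that $G(N_\al)$ contains the $r_\al/C$-neighborhood of $s_\al(W)$. So if $x\in e_{w\al}(P)$, then \eqref{bilip} and \eqref{self} give
$$G(B(x,Cr_{w\al}))\supset s_wG(N_\al)\supset B(G(x),r_{w\al}/C).$$
This settles the points which lie in $e_w(P)$ for arbitrarily long words $w$. They include all points of $D$ and of the sets $e_w(D)$, because $D$ is covered by bases of cells.

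For any other $x$, take a longest word $w$, possibly empty, such that $x=e_w(x')$ with $x'\in\Int P$. By \eqref{bilip} and \eqref{self} it is enough to show that $G$ is good at $x'$ with a uniform constant. The point $x'$ lies neither in the interior nor in the base of any cell. If $x'\notin\partial U$, then $G=g_1$ around $x'$ by the end of Step~6, and so $G$ is $c_1$-good at $x'$.

Let $x'\in\partial U$, and let $z\in B(x',r)$ with $r$ small. If $z\notin U$, then $G(z)=g_0(z)$. If $z\in U$, then $g_0(z)$ lies in the ball of a nearest vertex. By (c) it is a value of $G$ on a cap near $z$, and this cap lies in $B(x',Cr)$. Hence $G(B(x',Cr))\supset g_0(B(x',r))$. Since $g_0$ is a fixed PL mapping which is positive on $\partial U$, the proof is complete.
\end{proof}

\section{Approximation by Lipschitz quotient mappings}\label{sec-approx}

Combining the last two sections, we obtain the general form of our result.

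\begin{theorem}\label{general}
Suppose that $f:M\to N$ has a system. Then there are $L,c>0$ and a mapping $F:M\to N$ which is locally $L$-Lipschitz and $c$-good at every point. Moreover $F(x)\in\St(x)$ for all $x$, and each $B_j$ is contained in the image under $F$ of a set near $x_j$.
\end{theorem}

\begin{proof}
Take $f_2$ and $\mathcal A$ from Proposition~\ref{prepare}. Put $F=\pi s_\al Ge_\al^{-1}$ on $e_\al(P)$ for $\al\in\mathcal A$, and $F=\pi f_2$ elsewhere. The pieces agree on common boundaries, and all constants are uniform by finite type.

At the points of $e_\al(\Int P\cup D)$ the mapping $F$ is good by Theorem~\ref{fill}. At the remaining boundary points of caps it is good by (b). Around any other point $F=\pi f_2$, and the determinants of $f_2$ have one sign there. The last two assertions follow from (d) and (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $f$ be quasi-monotone. Cover $N$ by the interiors of finitely many PL balls of diameter less than $\e$. For each ball $B$ of the cover, the components of $f^{-1}(\Int B)$ are open and all meet one compact fiber, so there are finitely many of them.

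Let $\Omega$ be such a component. Choose $x\in\Omega$ and take the pair $(x,B)$. Next cover $\partial B$ by finitely many relatively open sets $O\subset B$, each convex in the chart of $B$ and contained in the interior of some ball $B'$ of the cover. For each $O$ choose $x'\in\Omega$ with $f(x')\in O$, and take the pair $(x',B')$.

The finitely many pairs obtained from all $B$ and $\Omega$ satisfy (S1). They satisfy (S2) as well, because the point of any pair with ball $B$ lies in one of the path connected sets $\Omega$ just considered. Theorem~\ref{general} and Lemma~\ref{good} give a Lipschitz quotient mapping within $5\e$ of $f$.

Conversely, let $f$ be a uniform limit of open mappings $F_k$. Let $V\subset N$ be open and connected, let $\Omega$ be a component of $f^{-1}(V)$, and let $x\in\Omega$ and $y\in V$. Choose a connected open set $V'$ containing $f(x)$ and $y$, with $\overline{V'}\subset V$. For large $k$, the component of $x$ in $F_k^{-1}(V')$ lies in $\Omega$ and contains a point $x_k$ with $F_k(x_k)=y$. Any limit point of $(x_k)$ is mapped by $f$ to $y$, and so lies in $\overline\Omega\cap f^{-1}(V)=\Omega$.
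\end{proof}

\begin{proof}[Proof of Theorem~\ref{euclid}]
Suppose that for some $r,\e,\omega>0$:
\begin{itemize}
\item[(i)] $|f(x)-f(x')|\le\e$ whenever $|x-x'|\le r$;
\item[(ii)] whenever $|y-f(x)|\le\e+\omega$, there is $x'$ with $|x'-x|\le r$ and $|y-f(x')|\le\e$.
\end{itemize}
We show that there is a Lipschitz quotient mapping within $202\e$ of $f$. After rescaling, $r=\e=1$. Round the values of $f$ on $\Z^n$ to $\Z^m$, and interpolate on a periodic triangulation of the unit cubes with vertex set $\Z^n$. This gives a mapping $f_0$ of finite type with $|f_0-f|\le2$. For $x\in\Z^n$ let $B_x$ be the closed cube with center $f_0(x)$ and radius $20$. Clearly (S1) holds.

Let $y\in\partial B_x$, and let $y'$ be the midpoint of $[f_0(x),y]$. Apply (ii) successively to points of $[f_0(x),y']$ spaced at most $\omega$ apart, and then pass to a nearest $z\in\Z^n$. We get a polygonal path of bounded length from $x$ to $z$ on which $f_0$ stays within $4$ of $[f_0(x),y']$, and hence in $\Int B_x$. Moreover $|f_0(z)-y|\le14$. This is (S2). By Theorem~\ref{general} and Lemma~\ref{good}, there is a Lipschitz quotient mapping within $200$ of $f_0$.

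A uniform quotient mapping satisfies (i) and (ii) for every $\e$, with suitable $r$ and $\omega$. This proves (a).

Let $f$ be a coarse quotient mapping with constant $K$. Take $r$ corresponding to $R=K+2$, then $\e>K$ satisfying (i), and $\omega=1$. To get (ii), approximate within $K$ the point of $[f(x),y]$ at distance $\min(K+1,|y-f(x)|)$ from $f(x)$. The converse in (b) is immediate from the definitions.
\end{proof}

\section{Level sets of Lipschitz quotient mappings from $\R^n$ to $\R$}\label{sec-level}

We now prove Theorem~\ref{level}. We use the lifting lemma \cite[Lemma~4.4]{BJLPS}: if $f$ is continuous on $\R^n$ and co-Lipschitz with constant $1$, then every $1$-Lipschitz curve starting at $f(x)$ has a $1$-Lipschitz lift starting at $x$. Part (a) does not depend on the preceding sections.

\begin{proof}[Proof of Theorem~\ref{level}{\rm(a)}]
We may assume that the co-Lipschitz constant is $1$. Let $x_0\in E=f^{-1}(0)$ and $X=\overline{B(x_0,2r)}$. Only finitely many components of $X\cap\{\pm f>0\}$ meet the compact set $X\cap\{\pm f\ge r\}$. Lifting the curves $t\mapsto\pm t$, we see that each point of $E\cap B(x_0,r)$ lies in $\overline{\Omega}_+\cap\overline{\Omega}_-$ for two of these components, one of each sign.

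Fix such a pair, and let $Y$ be the component of $X\setminus\Omega_+$ containing $\Omega_-$. Since $X$ and $\Omega_+$ are connected, so is $X\setminus Y$ \cite[\S46]{K}. The cube $X$ is unicoherent, that is, two continua with union $X$ have a connected intersection \cite[\S57]{K}. Hence $Y\cap\overline{X\setminus Y}$ is a continuum. It contains $\overline\Omega_+\cap\overline\Omega_-$. As $X$ is locally connected, it lies in the boundary of $\Omega_+$ relative to $X$, and so in $E$.

Thus $E\cap B(x_0,r)$ is covered by finitely many continua in $E\cap X$. Those which contain $x_0$ form a connected neighborhood of $x_0$ in $E$. Since $x_0$ and $r$ were arbitrary, $E$ is locally connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{level}{\rm(b)}]
Let $E=f^{-1}(0)$, where $f$ has Lipschitz constant $L$ and co-Lipschitz constant $1$. Put $U_\pm=\{\pm f>0\}$. The lifts of $t\mapsto f(x)\pm t$ are the required curves, with $c=1/L$.

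For the converse let $M=\R^n\setminus E$ and $d(x)=d(x,E)$. Let $f$ be a fine rounding of the function equal to $\pm d$ on $U_\pm$. For each vertex $x$, let $B_x$ be the interval with end points $f(x)/b$ and $bf(x)$, where $b$ is large. Then (S1) holds.

Follow the given curve from $x$ for the time $4d(x)/c$. Along it
$$\max(d(x)-t,\,ct)\le d(\gamma(t))\le d(x)+t,$$
so it stays near $x$ and in $f^{-1}(\Int B_x)$. At a vertex $z$ nearest to its end we have $|f(z)|>|f(x)|$, and so $bf(x)\in\Int B_z$. Going three quarters of the way from $x$ to a nearest point of $E$ takes care of the other end point of $B_x$ in the same way. This is (S2).

Take $F$ from Theorem~\ref{general}. Since $F(x)\in\St(x)$, the function $|F|$ is comparable to $d$. So $F$ extends to a Lipschitz function on $\R^n$ with zero set $E$. Let $x\in E$, and let $\gamma_\pm$ be the two curves from $x$. For $0<t\le r$, the value $f(\gamma_\pm(t))$ lies in the interval $B_z$ of a nearest vertex, and hence in $F(B(x,Cr))$. Together with $0$, these values cover $(-cr/2,cr/2)$. Thus $F$ is good on $E$ with a uniform constant, and Lemma~\ref{good} finishes the proof.
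\end{proof}

\section{Example}

We close by showing that Theorem~\ref{level}(a) does not extend to a two-dimensional range.

\begin{example}\label{example}
For every $n\ge3$ there is a Lipschitz quotient mapping $F:\R^n\to\R^2$ such that $F^{-1}(0)$ has infinitely many components and is not locally connected.
\end{example}

\begin{proof}[Construction]
Let $Z=\{0\}\cup\{\pm2^k:k\in\Z\}$ and $E=\{x:x_1\in Z,\ x_2=0\}$. Let $\psi(s)=\pm\frac14d(s,Z)$, with opposite signs on adjacent components of $\R\setminus Z$. Let $f$ be a fine rounding of $x\mapsto(\psi(x_1),x_2)$ on $M=\R^n\setminus E$. For a large $b$ consider the PL discs
$$B^\pm(\rho)=\{y\in\R^2:\ \rho/b\le|y|\le b\rho,\ \pm y_1\le2|y_2|\}.$$
To each vertex $x$ with $d(x_1,Z)\le2|x_2|$ we assign both discs $B^\pm(|x_2|)$.

To get (S1), increase $|x_2|$ until it is at least $d(x_1,Z)$, and pass to a nearest vertex. The value $\psi(x_1)$ is constant during the first move, so one of the two signs works.

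We check (S2) for $B^+(\rho)$, where $\rho=|x_2|$; the other sign is symmetric. Keeping $d(x_1,Z)\le2\rho$, move $x_1$ by at most $C\rho$ to a point of $Z$ of modulus at least $\rho$. Then move it by $\rho/4$ to the side where $\psi<0$. Now $x_2$ can run through all of $[-2\rho,2\rho]$ while $f$ stays in $\Int B^+(\rho)$.

Given $y\in\partial B^+(\rho)$, stop at a vertex $z$ with $z_2y_2\ge0$, with $|z_2|$ close to $2\rho$ if $|y|\ge\rho$, and close to $\rho/2$ otherwise. If $y_1<2|y_2|$, use the disc $B^+(|z_2|)$; then the interiors of the two discs have a connected intersection. Otherwise use $B^-(|z_2|)$. The intersection then has an upper and a lower component, and the one containing $f(z)$ has $y$ in its closure.

Theorem~\ref{general} gives $F$ with $|F(x)|$ comparable to $d(x,E)$. It extends to a Lipschitz mapping on $\R^n$ with $F^{-1}(0)=E$. If $x\in E$ and $0<t\le r$, the two discs of a vertex nearest to $x+(0,t,0,\dots,0)$ cover $\{|y|=t\}$. Hence $F(B(x,Cr))\supset B(0,r)$, and $F$ is co-Lipschitz by Lemma~\ref{good}.
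\end{proof}

\begin{thebibliography}{99}

\bibitem{BJLPS} S.~Bates, W.~B. Johnson, J.~Lindenstrauss, D.~Preiss and G.~Schechtman, \emph{Affine approximation of Lipschitz functions and nonlinear quotients}, Geom. Funct. Anal. \textbf{9} (1999), 1092--1127.

\bibitem{C} M.~Cs\"ornyei, \emph{Can one squash a space into the plane without squashing?}, Geom. Funct. Anal. \textbf{11} (2001), 933--952.

\bibitem{DP} D.~Drasin and P.~Pankka, \emph{Sharpness of Rickman's Picard theorem in all dimensions}, Acta Math. \textbf{214} (2015), 209--306.

\bibitem{Gr} M.~Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, 1999.

\bibitem{HR} J.~Heinonen and S.~Rickman, \emph{Geometric branched covers between generalized manifolds}, Duke Math. J. \textbf{113} (2002), 465--529.

\bibitem{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension theory}, Princeton University Press, 1948.

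\bibitem{I} A.~D. Ioffe, \emph{Metric regularity and subdifferential calculus}, Russian Math. Surveys \textbf{55} (2000), 501--558.

\bibitem{JLPS} W.~B. Johnson, J.~Lindenstrauss, D.~Preiss and G.~Schechtman, \emph{Uniform quotient mappings of the plane}, Michigan Math. J. \textbf{47} (2000), 15--31.

\bibitem{K} K.~Kuratowski, \emph{Topology}, Vol.~II, Academic Press, 1968.

\bibitem{LP} E.~Le~Donne and P.~Pankka, \emph{Closed BLD-elliptic manifolds have virtually Abelian fundamental groups}, New York J. Math. \textbf{20} (2014), 209--216.

\bibitem{P} E.~Prywes, \emph{A bound on the cohomology of quasiregularly elliptic manifolds}, Ann. of Math. \textbf{189} (2019), 863--883.

\bibitem{R} B.~Randrianantoanina, \emph{On the structure of level sets of uniform and Lipschitz quotient mappings from $\R^n$ to $\R$}, Geom. Funct. Anal. \textbf{13} (2003), 1329--1358.

\bibitem{Ri} S.~Rickman, \emph{The analogue of Picard's theorem for quasiregular mappings in dimension three}, Acta Math. \textbf{154} (1985), 195--242.

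\bibitem{RS} C.~P. Rourke and B.~J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem{W75} J.~J. Walsh, \emph{Monotone and open mappings on manifolds. I}, Trans. Amer. Math. Soc. \textbf{209} (1975), 419--432.

\bibitem{W76} J.~J. Walsh, \emph{Monotone and open mappings onto ANR's}, Proc. Amer. Math. Soc. \textbf{60} (1976), 286--288.

\bibitem{W79} J.~J. Walsh, \emph{Isotoping mappings to open mappings}, Trans. Amer. Math. Soc. \textbf{250} (1979), 121--145.

\bibitem{Z} S.~Zhang, \emph{Coarse quotient mappings between metric spaces}, Israel J. Math. \textbf{207} (2015), 961--979.

\end{thebibliography}

\end{document}
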